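\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\title[The polygon multiplier on $L^4$]{The sharp $L^4$ bound for the polygon multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{abstract}
We show that the Fourier projection onto any convex polygon with $N$ sides has norm $O(\log N)$ on $L^4(\R^2)$, and that the regular polygon attains this order. This settles the endpoint case of C\'ordoba's polygon problem and answers a question of Di Plinio and Parissis \cite{DP}. The upper bound comes from an identity of Cotlar type, which dominates the Fourier transform of the squared modulus of the projection by maximal partial sums. As an application, we find the sharp $L^4$ bound for partial sums of double Fourier series over arbitrary convex sets.
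\end{abstract}

\maketitle

\section{Introduction}

For a bounded function $m$ on $\R^2$, let $T_m$ be the operator with $\widehat{T_mf}=m\widehat f$, and write $T_E$ when $m=1_E$. Fefferman \cite{Fefferman} proved that the projection onto a disc is unbounded on $L^p(\R^2)$ for all $p\ne2$. The projection onto a convex polygon is bounded for $1<p<\infty$, being a composition of half-plane projections. The \emph{polygon problem} asks how its norm grows with the number of sides.

C\'ordoba \cite{Cordoba} showed that, for the regular $N$-gon $P_N$, the growth is at most a power of $\log N$ when $\frac43\le p\le4$. These are the endpoints of the Carleson--Sj\"olin theorem \cite{CS}, and beyond them the growth is polynomial. As explained in \cite{ADHPR}, C\'ordoba's argument cannot give an exponent below $\frac54$ near the endpoints. The following improvement was found more recently.

\begin{theorem}[Accomazzo, Di Plinio, Hagelstein, Parissis, Roncal \cite{ADHPR}]\label{old}
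For $\frac43<p<4$,
\[
\|T_{P_N}\|_{L^p\to L^p}\le C_p(\log N)^{4\left|\frac12-\frac1p\right|}.
\]
\end{theorem}

The lower bound recorded in \cite{ADHPR} comes from Besicovitch sets and has exponent $|\frac12-\frac1p|$, which is $\frac14$ at the endpoint. In their survey, Di Plinio and Parissis \cite[Section~7]{DP} ask for the sharp growth of the strong or restricted type norm of $T_{P_N}$ on $L^4$. Our main result determines the strong type norm. Its upper bound needs no assumption on the lengths or directions of the sides.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ with the following properties. If $P\subset\R^2$ is an intersection of $N\ge2$ half-planes, then
\begin{equation}\label{upper}
\|T_Pf\|_4\le C\log N\,\|f\|_4 .
\end{equation}
For the regular $N$-gon,
\begin{equation}\label{lower}
\|T_{P_N}\|_{L^4\to L^{4,\infty}}\ge c\log N .
\end{equation}
In particular, the norm of $T_{P_N}$ on $L^4$, and hence on $L^{4/3}$, is comparable to $\log N$.
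\end{theorem}

The proofs in \cite{Cordoba,ADHPR} cut the polygon into smooth pieces and estimate these through directional maximal functions and square functions. They rely on the sides being well distributed. We keep only the classical first step from \cite{CS,Cordoba}, which is to square and apply Plancherel's theorem. If $K$ is the epigraph of a convex function and $u=T_Kf$, then
\[
\widehat{|u|^2}(\zeta)=\int_{\R^2}1_K(\eta+\zeta)\,1_K(\eta)\,\widehat f(\eta+\zeta)\overline{\widehat f(\eta)}\dd\eta .
\]
By convexity, one of the two indicators is redundant to the left of a certain vertical line, and the other is redundant to its right. One copy of $u$ can therefore be replaced by $f$, as in Cotlar's identity for the Hilbert transform \cite{Cotlar}. The line depends on $\zeta$, so we are left with maximal partial sums of Fourier transforms. The Rademacher--Menshov argument bounds these at the cost of one logarithm.

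The same computation shows that the restricted type norm is of strictly smaller order. It also essentially halves the exponent in Theorem \ref{old}, for all convex polygons.

\begin{theorem}\label{restricted}
Let $P$ be an intersection of $N\ge2$ half-planes and let $\varepsilon>0$. If $|f|\le1_E$, then
\[
\|T_Pf\|_4\le C_\varepsilon(\log N)^{\frac12+\varepsilon}|E|^{\frac14}.
\]
Consequently $\|T_P\|_{L^p\to L^p}\le C_{p,\varepsilon}(\log N)^{2|\frac12-\frac1p|+\varepsilon}$ for $\frac43<p<4$.
\end{theorem}

We do not claim that Theorem \ref{restricted} is sharp, and we do not determine the exact order of the restricted type norm.

Since \eqref{upper} is uniform over all convex polygons, it has consequences for general convex sets. For bounded $K\subset\R^2$ and $f\in L^1(\T^2)$, put
\[
S_Kf(x)=\sum_{k\in K\cap\Z^2}\widehat f(k)e^{2\pi ik\cdot x}.
\]

\begin{theorem}\label{convex}
Let $\phi\in\mathcal S(\R^2)$ have integral one. For large $R$, both
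\[
\sup_K\|S_K\|_{L^4(\T^2)\to L^4(\T^2)}\qquad\text{and}\qquad\sup_K\|T_{1_K*\phi}\|_{L^4(\R^2)\to L^4(\R^2)}
\]
are comparable to $\log R$. Here the suprema run over all convex sets of diameter at most $R$, and the constants for the second may depend on $\phi$.
\end{theorem}

The closest earlier result is due to Carbery and Seeger \cite{CarberySeeger}, who recently obtained the sharp $L^4$ bound for mollifications of the disc multiplier. For Riesz means of positive order over general convex sets, see Seeger and Ziesler \cite{SZ}.

\section{Main Argument}

Throughout, $\F g=\widehat g$ and $L=1+\log_2N$. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $N$, of the polygon and of the functions involved. In this section we fix exponents
\[
4\le q<\infty,\qquad \frac1q+\frac1r=\frac12,
\]
on which the constants may depend. Only $q=r=4$ is needed for Theorem \ref{main}. For $g,h\in L^2(\R^2)$ and every $\zeta\in\R^2$,
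\begin{equation}\label{product}
\F(g\overline h)(\zeta)=\int_{\R^2}\widehat g(\eta+\zeta)\overline{\widehat h(\eta)}\dd\eta .
\end{equation}

We use M. Riesz's theorem that half-plane projections are bounded on $L^p$ for $1<p<\infty$. We also use Rubio de Francia's inequality \cite{RdF}: for $2\le p<\infty$ and any family $\mathcal I$ of disjoint intervals in $\R$,
\begin{equation}\label{rdf}
\Big\|\Big(\sum_{I\in\mathcal I}|T_{I\times\R}f|^2\Big)^{1/2}\Big\|_p\le C_p\|f\|_p .
\end{equation}
This is the one-dimensional theorem applied on each horizontal line.

Given $F_1,\dots,F_N\in L^1\cap L^2$, define
\[
\mathcal M[F_k](\zeta)=\max_{1\le a\le b\le N}\Big|\sum_{k=a}^b\widehat{F_k}(\zeta)\Big| .
\]
The first lemma is the Rademacher--Menshov inequality, in the form that we need.

\begin{lemma}\label{RM}
Suppose that
\[
\sum_{J\in\mathcal J}\Big\|\sum_{k\in J}F_k\Big\|_2^2\le A^2
\]
for every family $\mathcal J$ of disjoint intervals of integers in $\{1,\dots,N\}$. Then $\|\mathcal M[F_k]\|_2\le2LA$.
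\end{lemma}

\begin{proof}
Let $\mathcal J_\nu$ be the family of dyadic intervals of $2^\nu$ integers contained in $\{1,\dots,N\}$. Every interval of integers in $\{1,\dots,N\}$ is a disjoint union of dyadic intervals, with at most two from each $\mathcal J_\nu$. Hence
\[
\mathcal M[F_k]\le2\sum_{0\le\nu\le\log_2N}\Big(\sum_{J\in\mathcal J_\nu}\Big|\sum_{k\in J}\widehat{F_k}\Big|^2\Big)^{1/2}.
\]
By Plancherel's theorem, each of the at most $L$ terms of the outer sum has $L^2$ norm at most $A$.
\end{proof}

The next lemma concerns the vector-valued inequality for half-planes that appears in Meyer's lemma \cite{Fefferman}. Logarithmic bounds for it are known from the theory of directional maximal functions; see \cite{ADHPR}. Our proof is related to the folklore $L^2$ bound for the maximal directional Hilbert transform \cite[Section~4]{DP}, and it is a model for what follows.

\begin{lemma}\label{meyer}
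Let $\Pi_k=\{\xi:\xi_2>s_k\xi_1+b_k\}$ with $s_1\le\dots\le s_N$. Let $f_k\in L^2\cap L^q$ and $u_k=T_{\Pi_k}f_k$. Then
\[
\Big\|\sum_k|u_k|^2\Big\|_2\le4L\,\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_q\,\Big\|\Big(\sum_k|u_k|^2\Big)^{1/2}\Big\|_r .
\]
\end{lemma}

\begin{proof}
Fix $\zeta$. If $\zeta_2\ge s_k\zeta_1$, then $\eta\in\Pi_k$ implies $\eta+\zeta\in\Pi_k$, and \eqref{product} gives
\[
\F(|u_k|^2)(\zeta)=\F(f_k\overline{u_k})(\zeta).
\]
If $\zeta_2<s_k\zeta_1$, then $\eta+\zeta\in\Pi_k$ implies $\eta\in\Pi_k$, and
\[
\F(|u_k|^2)(\zeta)=\F(u_k\overline{f_k})(\zeta).
\]
As the slopes are ordered, each case occurs for an interval of indices $k$. Thus
\[
\Big|\F\Big(\sum_k|u_k|^2\Big)\Big|\le\mathcal M[f_k\overline{u_k}]+\mathcal M[u_k\overline{f_k}] .
\]
For a family $\mathcal J$ of disjoint intervals, the Cauchy--Schwarz inequality gives
\[
\sum_{J\in\mathcal J}\Big|\sum_{k\in J}f_k\overline{u_k}\Big|^2\le\Big(\sum_k|f_k|^2\Big)\Big(\sum_k|u_k|^2\Big).
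\]
The claim now follows from H\"older's inequality, Lemma \ref{RM} and Plancherel's theorem.
\end{proof}

We now come to the central estimate.

\begin{lemma}\label{epi}
Let $\gamma:\R\to\R$ be convex and piecewise affine with $N$ pieces, and let $K=\{\xi:\xi_2>\gamma(\xi_1)\}$. If $f\in L^2\cap L^q$ and $u=T_Kf$, then $u\in L^2\cap L^q$ and
\[
\|u\|_4^2\lesssim L\,\|f\|_q\|u\|_r .
\]
\end{lemma}

\begin{proof}
Choose $-\infty=a_0<a_1<\dots<a_N=\infty$ so that $\gamma(t)=s_kt+b_k$ on $I_k=[a_{k-1},a_k)\cap\R$. By convexity, $s_1\le\dots\le s_N$. With $\Pi_k$ as in Lemma \ref{meyer}, set
\[
f_k=T_{I_k\times\R}f,\qquad u_k=T_{I_k\times\R}u=T_{\Pi_k}f_k .
\]
Then $u=\sum_ku_k\in L^2\cap L^q$ by Riesz's theorem.

Fix $\zeta$ with $\zeta_1>0$. By convexity, the function
\[
D(t)=\gamma(t+\zeta_1)-\gamma(t)
\]
is nondecreasing. The nonempty sets among $I_i\cap(I_j-\zeta_1)$ partition $\R$ into finitely many intervals. Let $W=I_i\cap(I_j-\zeta_1)$ be the last of these that contains a point where $D\le\zeta_2$, or the first one if there is no such point. Then
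\[
D\le\zeta_2\ \text{ to the left of }W,\qquad D>\zeta_2\ \text{ to the right of }W.
\]
We split the integral
\[
\F(|u|^2)(\zeta)=\int_{\R^2}\widehat u(\eta+\zeta)\overline{\widehat u(\eta)}\dd\eta
\]
into three parts, according to the position of $\eta_1$ relative to $W$.

Suppose that $\eta_1$ is to the left of $W$. If $\eta\in K$, then
\[
\eta_2+\zeta_2>\gamma(\eta_1)+D(\eta_1)=\gamma(\eta_1+\zeta_1),
\]
so that $\eta+\zeta\in K$. The integrand therefore equals $\widehat f(\eta+\zeta)\overline{\widehat u(\eta)}$. The left endpoint of $W$ is $\max(a_{i-1},a_{j-1}-\zeta_1)$, so the region of integration is either $\{\eta_1<a_{i-1}\}$ or $\{\eta_1+\zeta_1<a_{j-1}\}$. By \eqref{product}, this part of the integral is one of
\[
\sum_{k<i}\F(f\overline{u_k})(\zeta),\qquad\sum_{k<j}\F(f_k\overline u)(\zeta).
\]

Suppose next that $\eta_1$ is to the right of $W$. If $\eta+\zeta\in K$, then
\[
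\eta_2>\gamma(\eta_1+\zeta_1)-\zeta_2>\gamma(\eta_1),
\]
so that $\eta\in K$. Now the integrand equals $\widehat u(\eta+\zeta)\overline{\widehat f(\eta)}$. The region is either $\{\eta_1\ge a_i\}$ or $\{\eta_1+\zeta_1\ge a_j\}$, and this part is one of
\[
\sum_{k>i}\F(u\overline{f_k})(\zeta),\qquad\sum_{k>j}\F(u_k\overline f)(\zeta).
\]

Finally, the part with $\eta_1\in W$ is exactly $\F(u_j\overline{u_i})(\zeta)$. We have shown that, on the half-plane $\zeta_1>0$,
\begin{equation}\label{pointwise}
\begin{split}
|\F(|u|^2)|\le{}&\mathcal M[f\overline{u_k}]+\mathcal M[f_k\overline u]+\mathcal M[u\overline{f_k}]+\mathcal M[u_k\overline f]\\
&+\Big(\sum_{i,j=1}^N|\F(u_j\overline{u_i})|^2\Big)^{1/2}.
\end{split}
\end{equation}
Since $|u|^2$ is real, the $L^2$ norm of the left-hand side over this half-plane is $2^{-1/2}\|u\|_4^2$. It remains to estimate the five terms on the right in $L^2(\R^2)$.

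Let $\mathcal J$ be a family of disjoint intervals of indices. The sets $\bigcup_{k\in J}I_k$, $J\in\mathcal J$, are disjoint intervals in $\R$. By H\"older's inequality and \eqref{rdf},
\[
\sum_{J\in\mathcal J}\Big\|\sum_{k\in J}f\overline{u_k}\Big\|_2^2\le\|f\|_q^2\,\Big\|\Big(\sum_{J\in\mathcal J}\Big|\sum_{k\in J}u_k\Big|^2\Big)^{1/2}\Big\|_r^2\lesssim\|f\|_q^2\|u\|_r^2 .
\]
The same bound holds with $f_k\overline u$ in place of $f\overline{u_k}$, by applying \eqref{rdf} to $f$ in $L^q$. The other two sequences are the complex conjugates of these. By Lemma \ref{RM}, each of the four maximal terms has $L^2$ norm $\lesssim L\|f\|_q\|u\|_r$.

By Plancherel's theorem, the last term in \eqref{pointwise} has $L^2$ norm
\[
\Big(\sum_{i,j}\int|u_i|^2|u_j|^2\Big)^{1/2}=\Big\|\sum_k|u_k|^2\Big\|_2 .
\]
Lemma \ref{meyer} and two applications of \eqref{rdf} bound this by $CL\|f\|_q\|u\|_r$ as well.
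\end{proof}

\begin{proof}[Proof of \eqref{upper}]
Take $q=r=4$ in Lemma \ref{epi} and divide by $\|u\|_4$, which is finite. This proves \eqref{upper} for epigraphs.

For general $P$, rotate so that none of the boundary lines is vertical. Up to a null set, and possibly after a reflection, $P$ is then either an epigraph or of the form
\[
P=\{\xi:\gamma_-(\xi_1)<\xi_2<\gamma_+(\xi_1)\},
\]
where $\gamma_-$ and $-\gamma_+$ are convex and piecewise affine with at most $N$ pieces. The set $I=\{\gamma_-<\gamma_+\}$ is an interval, and
\begin{equation}\label{split}
1_P(\xi)=1_I(\xi_1)\big(1_{\{\xi_2>\gamma_-(\xi_1)\}}+1_{\{\xi_2<\gamma_+(\xi_1)\}}-1\big).
\end{equation}
The first factor is an $L^4$ multiplier with norm bounded independently of $I$. The terms in the second are covered by the case of epigraphs and by reflection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{restricted}]
By \eqref{split}, it suffices to prove the first claim for an epigraph $K$. Let $|E|<\infty$, $u=T_Kf$ and $\theta=4/q$. Then $\frac1r=\frac{1-\theta}2+\frac\theta4$, and therefore
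\[
\|u\|_r\le\|u\|_2^{1-\theta}\|u\|_4^\theta\le|E|^{\frac{1-\theta}2}\|u\|_4^\theta .
\]
Lemma \ref{epi} gives $\|u\|_4^{2-\theta}\lesssim L|E|^{(2-\theta)/4}$. Taking $q$ large proves the first claim. The second follows by real interpolation with the $L^2$ bound, and by duality.
\end{proof}

\section{The lower bound}

The example superposes two classical effects. Besicovitch compression, as in \cite{Fefferman}, contributes a factor $(\log N)^{1/4}$. Focusing from $\log N$ dyadic distances contributes a factor $(\log N)^{3/4}$. For the case of the disc, compare \cite{CarberySeeger}. We prove a statement that is stable under small perturbations, since this is needed in the next section.

\begin{lemma}\label{example}
Let $N$ be sufficiently large, and let $P$ be a regular $N$-gon inscribed in the circle $|\xi|=N^3$. If $m$ is bounded and $\|m-1_P\|_2\le N^{-2}$, then
\[
\|T_m\|_{L^4\to L^{4,\infty}}\gtrsim\log N .
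\]
\end{lemma}

\begin{proof}
Choose $n$ with $8^n\le N<8^{n+1}$, and put $\delta=2^{-n}$.

We begin with Keich's form of the Besicovitch set \cite{Keich}. For $a=\sum_{i=1}^n\epsilon_i2^{-i}$ with $\epsilon_i\in\{0,1\}$, let
\[
\ell_a(t)=\sum_{i=1}^n\epsilon_i2^{-i}\Big(t-\frac{i-1}n\Big),
\]
which has slope $a$ and satisfies $|\ell_a(0)|\le1$. Let
\[
Z=\bigcup_a\{x:0\le x_1\le1,\ |x_2-\ell_a(x_1)|\le2\delta\}.
\]
Suppose that $\frac{k-1}n\le t\le\frac kn$. The sum of the terms of $\ell_a(t)$ with $i<k$ takes at most $2^{k-1}$ values. The remaining terms contribute at most
\[
\sum_{i\ge k}2^{-i}\,\frac{i-k+1}n=\frac{4\cdot2^{-k}}n
\]
in absolute value. The section of $Z$ above $t$ thus has length at most $4/n+2^{k+1}\delta$. Integrating in $t$, we get
\begin{equation}\label{Z}
|Z|\le 8/n .
\end{equation}

Let $\Sigma$ be the set of $s\in[0,1)$ such that $(1,s)$ is an inner normal to a side of $P$. It is $1/N$-separated, and $N/16\le\#\Sigma\le N$. For $s\in\Sigma$, choose $a$ with $a\le s<a+\delta$ and define
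\[
U_s=\{x:|x_2-\ell_a(0)-sx_1|\le\delta\},\qquad f_s=1_{U_s\cap\{2^n\le x_1\le4^n\}} .
\]

We first estimate the overlap of these functions. If $f_s(x)\ne0$, then $|x_2-sx_1|\le2$. This confines $s$ to an interval of length $4/x_1\le4\delta$, and leaves at most six choices of $a$. For each of them, $s$ lies in an interval of length $2\delta/x_1$. Since $\delta N\ge4^n\ge x_1$, we find
\[
\sum_sf_s(x)^2\le6\Big(1+\frac{2\delta N}{x_1}\Big)\le\frac{18\,\delta N}{x_1}.
\]
The sum is supported where $2^n\le x_1\le4^n$ and $|x_2|\le2x_1$. Hence
\begin{equation}\label{input}
\Big\|\sum_sf_s^2\Big\|_2\lesssim n^{1/2}\delta N .
\end{equation}

Let $\Pi_s=\{\xi:\xi_1+s\xi_2>0\}$. Then
\[
T_{\Pi_s}g(x)=\frac12g(x)+\frac i{2\pi}\,\mathrm{p.v.}\!\int_\R g\big(x-t(1,s)\big)\frac{\mathrm dt}t .
\]
The parallelogram $U_s\cap\{0\le x_1\le1\}$ lies in $Z$ and has area $2\delta$. Almost everywhere on it,
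\[
|T_{\Pi_s}f_s(x)|=\frac1{2\pi}\log\frac{4^n-x_1}{2^n-x_1}\ge\frac{n\log2}{2\pi}.
\]
Therefore
\begin{equation}\label{output}
\sum_s\int_Z|T_{\Pi_s}f_s|^2\gtrsim n^2\delta N .
\end{equation}

We transfer this to the polygon by Meyer's argument \cite{Fefferman}. Let $\omega_s$ be the midpoint of the side corresponding to $s$. The sets $P-\omega_s$ and $\Pi_s$ agree almost everywhere in the disc $|\xi|\le N^2$. For a bounded convex set $E$ with perimeter $\operatorname{per}(E)$, one has
\begin{equation}\label{per}
\|1_E(\cdot+h)-1_E\|_2^2\lesssim\operatorname{per}(E)\,|h| .
\end{equation}
Averaging over $|h|=1/\rho$ and using Plancherel's theorem gives
\[
\int_{|\xi|\ge\rho}|\widehat{1_E}|^2\lesssim\operatorname{per}(E)/\rho .
\]
The support of $f_s$ has perimeter $\lesssim N$, so
\begin{equation}\label{error}
\sum_s\|T_{P-\omega_s}f_s-T_{\Pi_s}f_s\|_2^2\lesssim N\cdot\frac N{N^2}=1 .
\end{equation}
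With independent random signs $\sigma_s$, let
\[
G(x)=\sum_s\sigma_se^{2\pi i\omega_s\cdot x}f_s(x).
\]
Then
\[
\E\int_Z|T_PG|^2=\sum_s\int_Z|T_{P-\omega_s}f_s|^2 .
\]
Also $\|\widehat G\|_\infty\le\sum_s\|f_s\|_1\le2N^2$, and so $\|T_mG-T_PG\|_2\le2$. Since $n^2\delta N\to\infty$, the estimates \eqref{output} and \eqref{error} yield, for large $N$,
\[
\E\int_Z|T_mG|^2\gtrsim n^2\delta N .
\]

Now let $A=\|T_m\|_{L^4\to L^{4,\infty}}$. For any $g$ we have $\int_Z|g|^2\le2|Z|^{1/2}\|g\|_{4,\infty}^2$. Khintchine's inequality, \eqref{Z} and \eqref{input} then give
\[
\E\int_Z|T_mG|^2\le2A^2|Z|^{1/2}\big(\E\|G\|_4^4\big)^{1/2}\lesssim A^2|Z|^{1/2}\Big\|\sum_sf_s^2\Big\|_2\lesssim A^2\delta N .
\]
Comparing the last two displays, we conclude that $A\gtrsim n\gtrsim\log N$.
\end{proof}

\begin{proof}[Proof of \eqref{lower}]
The norm in question is unchanged when the polygon is translated or dilated. For large $N$, apply Lemma \ref{example} with $m=1_P$. The finitely many remaining values of $N$ only affect the constant.
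\end{proof}

This completes the proof of Theorem \ref{main}. Note that \eqref{Z}, \eqref{input} and \eqref{output} also show that the factor $L$ in Lemma \ref{meyer} has the right order when $q=r=4$.

\section{General convex sets}

\begin{proof}[Proof of Theorem \ref{convex}]
Let $A(R)$ and $B(R)$ denote the first and the second supremum. We show that
\[
\log R\lesssim B(R)\lesssim A(R)\lesssim\log R .
\]

For the last inequality, let $K$ be convex with diameter at most $R$. We may assume that it contains a lattice point. For small $\varepsilon>0$, the polygon
\[
P=\operatorname{conv}(K\cap\Z^2)+[-\varepsilon,\varepsilon]^2
\]
contains the same lattice points as $K$, and has none on its boundary. It has at most $(R+1)^2+4$ sides. By de Leeuw's theorem \cite{deLeeuw}, an $L^4(\R^2)$ multiplier which is continuous at every lattice point restricts to an $L^4(\T^2)$ multiplier of no larger norm. So \eqref{upper} gives $A(R)\lesssim\log R$.

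The middle inequality is an extension argument of the type used by Jodeit \cite{Jodeit}. We have
\[
1_K*\phi(\xi)=\int_{[0,1)^2}\sum_{k\in(K-\theta)\cap\Z^2}\phi(\xi-\theta-k)\dd\theta .
\]
It is therefore enough to bound $T_m$ for $m=\sum_{k\in K'\cap\Z^2}\phi(\cdot-k)$, where $K'$ is a translate of $K$. Let $\psi$ be the inverse Fourier transform of $\phi$. For $f\in\mathcal S(\R^2)$, define the periodic functions
\[
F_z(y)=\sum_{\nu\in\Z^2}\psi(z-y-\nu)f(y+\nu),\qquad z\in\R^2 .
\]
The kernel of $T_m$ is $\psi(x)\sum_{k\in K'\cap\Z^2}e^{2\pi ik\cdot x}$, and so $T_mf(x)=(S_{K'}F_x)(x)$. Let $Q$ be a unit square and let $x\in Q$. The Sobolev embedding $W^{1,4}(Q)\subset L^\infty(Q)$, applied in the variable $z$, gives
\[
|T_mf(x)|^4\lesssim\sum_{|\alpha|\le1}\int_Q|(S_{K'}\partial_z^\alpha F_z)(x)|^4\dd z .
\]
Integrate over $x\in Q$ and sum over a tiling of the plane by unit squares. This yields
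\[
\|T_mf\|_4^4\lesssim A(R)^4\sum_{|\alpha|\le1}\int_{\R^2}\|\partial_z^\alpha F_z\|_{L^4(\T^2)}^4\dd z\lesssim A(R)^4\|f\|_4^4 .
\]
In the last step we used the consequence
\[
|\partial_z^\alpha F_z(y)|^4\lesssim\sum_\nu|\partial^\alpha\psi(z-y-\nu)|\,|f(y+\nu)|^4
\]
of H\"older's inequality. Thus $B(R)\lesssim A(R)$.

For the first inequality, let $N$ be the largest integer with $2N^{11}\le R$, and let $P$ be as in Lemma \ref{example}. Put $\varepsilon=N^{-8}$ and $m=1_P*\phi_\varepsilon$, where $\phi_\varepsilon=\varepsilon^{-2}\phi(\cdot/\varepsilon)$. By \eqref{per} and Minkowski's inequality,
\[
\|m-1_P\|_2\le C_\phi(N^3\varepsilon)^{1/2}\le N^{-2}
\]
once $R$ is large. Lemma \ref{example} shows that $T_m$ has norm $\gtrsim\log N$ on $L^4$. Finally, $m$ is a dilate of $1_K*\phi$ with $K=N^8P$, and this set has diameter at most $R$. Hence $B(R)\gtrsim\log R$.
\end{proof}

\end{document}
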